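\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\numberwithin{equation}{section}
\def\mod{\operatorname{\mathsf{mod}}}
\def\Hom{\operatorname{\mathsf{Hom}}}
\def\End{\operatorname{\mathsf{End}}}
\def\Ext{\operatorname{\mathsf{Ext}}}
\def\rad{\operatorname{\mathsf{rad}}}
\def\rank{\operatorname{\mathsf{rank}}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\LL{\mathcal{L}}
\def\N{\mathcal{N}}
\def\Q{\mathcal{Q}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\fr{\mathfrak{r}}
\begin{document}
\title[Brauer--Thrall II in mixed characteristic]{The second Brauer--Thrall conjecture for artin algebras of mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
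\thanks{2020 {\em Mathematics Subject Classification.} 16G10, 16G30, 16G60, 16G70}
\thanks{{\em Key words and phrases.} Brauer--Thrall conjecture, artin algebra, mixed characteristic, generic module, almost split sequence, lattice}
\begin{abstract}
Let $\Lambda$ be a representation-infinite artin algebra whose center has perfect residue fields.
We do not assume that $\Lambda$ contains a field.
We prove that $\Lambda$ has a generic module and, if the residue fields are infinite, that the second Brauer--Thrall conjecture holds for $\Lambda$.
The proof lifts the module category of a representation-finite quotient to a category of lattices.
Reducing these lattices modulo another element leads to an algebra over a field.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

The two Brauer--Thrall conjectures, published by Jans \cite{J} in 1957, have shaped much of the representation theory of algebras.
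The first says that a representation-infinite algebra has indecomposable modules of arbitrarily large length.
Roiter \cite{R} proved it for algebras over a field, and Auslander \cite{Au} for all artin algebras.

The second says that, when the residue fields are infinite, there are infinitely many lengths in each of which one finds infinitely many indecomposable modules.
After work of Nazarova and Roiter \cite{NR}, it was established for algebras over an algebraically closed field by Bautista \cite{Ba} and Bongartz \cite{Bo}, and the case of an infinite perfect field follows by descent.
These proofs use multiplicative bases \cite{BGRS} and coverings \cite{BG}, and they need a ground field.
For general artin algebras, Smal{\o} \cite{S} showed that one infinite family suffices, and Crawley-Boevey \cite{CB} related such families to generic modules.
To our knowledge, the existence of the first family has remained open for algebras containing no field, such as algebras over truncated Witt vectors, even when the residue field is algebraically closed.

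In this paper we remove the need for a ground field.
By the residue fields of an artin algebra we mean those of its center.

\begin{thm}\label{main}
Let $\Lambda$ be a representation-infinite artin algebra with perfect residue fields.
\begin{enumerate}[\rm(1)]
\item
If the residue fields are infinite, then for infinitely many integers $n$ there exist infinitely many pairwise nonisomorphic indecomposable $\Lambda$-modules of length $n$.
\item
In any case, $\Lambda$ has a generic module.
\end{enumerate}
In particular, every representation-infinite finite ring has a generic module.
\end{thm}

Perfectness is the hypothesis already present in the known case of algebras over a field.
We do not settle the conjecture for imperfect residue fields.

Let $p$ be the residue characteristic.
Theorem \ref{main} cannot be read off from $\Lambda/p\Lambda$, which may be representation-finite.
Nor does it follow formally from the associated graded ring of the $p$-adic filtration, because families of modules need not lift from a degeneration.
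We construct instead an algebra over the residue field whose modules correspond exactly to those of $\Lambda$.

\begin{thm}\label{twin}
Let $O$ be a discrete valuation ring with uniformizer $\pi$ and algebraically closed residue field $k$.
Let $\Lambda$ be an $O$-algebra of finite length having an ideal $J$ such that $\pi J=0$ and $\Lambda/J$ is representation-finite.
Then there exist a finite-dimensional $k$-algebra $\Lambda'$ and a bijection between the isomorphism classes of finitely generated modules over $\Lambda$ and over $\Lambda'$ which preserves direct sums and lengths over $O$.
\end{thm}

The hypothesis holds whenever all proper quotients of $\Lambda$ are representation-finite, and this is the case needed for Theorem \ref{main}.
A version for an arbitrary residue field is given in Theorem \ref{transfer}.

Other results can be carried to mixed characteristic in the same way.
The following was proved by Bongartz \cite{Bo2} for algebras over an algebraically closed field.

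\begin{cor}\label{gaps}
Let $\Lambda$ be an artin algebra with algebraically closed residue fields.
If $\Lambda$ has an indecomposable module of length $n>1$, then it has one of length $n-1$.
\end{cor}

Section \ref{basic} fixes terminology and lists the results that we quote.
Section \ref{passage} contains the construction of the lattices and the proof of Theorem \ref{twin}.
Theorem \ref{main} and Corollary \ref{gaps} are deduced in Section \ref{families}.

\section{Basic notions}\label{basic}

We refer to \cite{ARS} for artin algebras and almost split sequences.

\begin{conv}
We denote by $O$ a discrete valuation ring with uniformizer $\pi$ and residue field $k$, and by $\ell$ the length of an $O$-module.
The {\em length} of a module over an algebra means its composition length.
Modules are right modules and, apart from generic modules, are finitely generated.
Subcategories are full and closed under isomorphisms.
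The composite of $f:X\to Y$ and $g:Y\to Z$ is written $gf$.
\end{conv}

\begin{dfn}
(1) An artin algebra is {\em representation-finite} if it has only finitely many isomorphism classes of indecomposable modules, and {\em representation-infinite} otherwise.\\
(2) A representation-finite $O$-algebra $\Delta$ of finite length is called {\em split} if $\End_\Delta(X)/\rad\End_\Delta(X)=k$ for every indecomposable module $X$.
This is automatic when $k$ is algebraically closed.\\
(3) An {\em $O$-order} is an $O$-algebra that is free of finite rank over $O$; no semisimplicity is required.
A {\em lattice} over it is a module that is free over $O$.\\
(4) The {\em endolength} of a module is its length over its endomorphism ring.
A {\em generic module} is an indecomposable module of infinite length and finite endolength.\\
(5) A {\em representation equivalence} is an additive functor that is full, dense and reflects isomorphisms.
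Such a functor induces a bijection on isomorphism classes which is compatible with direct sums.
\end{dfn}

\begin{dfn}
Let $\Delta$ be an artin algebra.\\
(1) We denote by $\fr$ the radical of the category $\mod\Delta$, and put $\fr^n=\Hom_\Delta$ for $n\le0$.
We set $G_n=\fr^n/\fr^{n+1}$, so that $G_n=0$ for $n<0$.\\
(2) For an indecomposable module $Z$, let $g_Z:\theta Z\to Z$ be a minimal right almost split map and $f_Z:\tau Z\to\theta Z$ its kernel.
If $Z$ is projective, then $\theta Z=\rad Z$ and $\tau Z=0$.
Otherwise $f_Z$ and $g_Z$ form an almost split sequence.
\end{dfn}

Our construction relies on the radical layers theorem of Igusa and Todorov.

\begin{thm}[\cite{IT}; see also \cite{I}]\label{layers}
Let $\Delta$ be an artin algebra, $X$ a module, $Z$ an indecomposable module and $n\ge1$.
The maps $f_Z$ and $g_Z$ induce an exact sequence
$$
0\to\fr^{n-2}(X,\tau Z)\to\fr^{n-1}(X,\theta Z)\to\fr^n(X,Z)\to0.
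$$
\end{thm}

\begin{rem}
Taking successive quotients gives, for $n\ge1$, exact sequences
\begin{equation}\label{right}
0\to G_{n-2}(X,\tau Z)\to G_{n-1}(X,\theta Z)\to G_n(X,Z)\to0.
\end{equation}
If $Z$ is not projective, then the theorem for $\Delta^{\rm op}$ and duality also give exact sequences
\begin{equation}\label{left}
0\to G_{n-2}(Z,X)\to G_{n-1}(\theta Z,X)\to G_n(\tau Z,X)\to0.
\end{equation}
\end{rem}

The following results are used only in Section \ref{families}.

\begin{thm}\label{known}
Let $A$ be a finite-dimensional algebra over an algebraically closed field, and let $\Lambda$ be an artin algebra.
\begin{enumerate}[\rm(1)]
\item
{\rm\cite{Ba,Bo}}
If $A$ is representation-infinite, then for infinitely many $n$ it has infinitely many isomorphism classes of indecomposable modules of dimension $n$.
\item
{\rm\cite{Bo2}}
If $A$ has an indecomposable module of length $n>1$, then it has one of length $n-1$.
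\item
{\rm\cite{S}}
If $\Lambda$ has infinitely many isomorphism classes of indecomposable modules of length $n$ for one value of $n$, then this holds for infinitely many values of $n$.
\item
{\rm\cite{CB}}
If $\Lambda$ has infinitely many isomorphism classes of indecomposable modules of bounded endolength, then it has a generic module.
\end{enumerate}
\end{thm}

\section{Passage to equal characteristic}\label{passage}

The central result of this section produces one category of lattices with two reductions.
The first is a given module category, and the second is the module category of a $k$-algebra.

\begin{thm}\label{lift}
Let $\Delta$ be a split representation-finite $O$-algebra of finite length.
Then there exist
\begin{itemize}
\item
an $O$-order $\Gamma$,
\item
an element $t\in\Gamma$, nilpotent modulo $\pi\Gamma$, with $t\Gamma=\Gamma t$ and $\Gamma/\Gamma t\cong\Delta$,
\item
a subcategory $\LL$ of $\Gamma$-lattices containing $\Gamma$ and closed under finite direct sums,
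\end{itemize}
such that the following hold for both $s=t$ and $s=\pi$.
\begin{enumerate}[\rm(1)]
\item
Multiplication by $s$ is injective on each $L\in\LL$, and $\ell(L/Ls)=\rank_OL$.
\item
The functor $\LL\to\mod(\Gamma/\Gamma s)$ given by $L\mapsto L/Ls$ is a representation equivalence.
\end{enumerate}
\end{thm}

\begin{proof}
{\em Step 1. A quiver with relations over $O$.}
We define a quiver whose vertices are representatives of the indecomposable $\Delta$-modules.
For each vertex $Z$ we may take $\tau Z$ to be a vertex or zero, and $\theta Z$ to be a direct sum $Y_1\oplus\cdots\oplus Y_m$ of vertices.
We draw one arrow $Y_i\to Z$ for each $i$.

Let $\Q$ be the category whose objects are formal finite direct sums of vertices and whose morphisms are matrices of $O$-linear combinations of paths.
Let $\fa$ be the ideal generated by the arrows; we use the same letter for its images in quotients of $\Q$.
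The arrows ending at $Z$ form a morphism $\widetilde g_Z:\theta Z\to Z$ in $\Q$.
There is an $O$-linear additive functor
$$
\rho:\Q\to\mod\Delta
$$
which is the identity on vertices and satisfies $\rho(\widetilde g_Z)=g_Z$.

Since $\Delta$ is split, every homomorphism $X\to Z$ between vertices is, up to an $O$-multiple of the identity when $X=Z$, an element of $\fr(X,Z)=g_Z\Hom_\Delta(X,\theta Z)$.
As $\Delta$ is representation-finite, $\fr$ is nilpotent.
Iterating the previous observation, we see that $\rho$ is full, and then that $\rho(\fa)=\fr$.
Choose $\widetilde f_Z\in\fa(\tau Z,\theta Z)$ with $\rho(\widetilde f_Z)=f_Z$.
Let $\fb$ be the ideal of $\Q$ generated by all the morphisms $\widetilde g_Z\widetilde f_Z$, and put
$$
\B_n=\Q/(\fb+\fa^{n+1})\quad(n\ge0),\qquad\B_n=0\quad(n<0).
$$

Let $X,Z$ be vertices, and put $\delta=1$ if $X=Z$ and $\delta=0$ otherwise.
Composition with $\widetilde g_Z$ is an isomorphism $\Q(X,\theta Z)\to\fa(X,Z)$, because a nontrivial path has a unique last arrow.
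It carries $\fa^n(X,\theta Z)$ onto $\fa^{n+1}(X,Z)$, and $\fb(X,\theta Z)+\widetilde f_Z\Q(X,\tau Z)$ onto $\fb(X,Z)$.
Hence for $n\ge0$ we have an exact sequence
\begin{equation}\label{mesh}
\B_{n-2}(X,\tau Z)\xrightarrow{\widetilde f_Z}\B_{n-1}(X,\theta Z)\xrightarrow{\widetilde g_Z}\B_n(X,Z)\to O^\delta\to0.
\end{equation}

{\em Step 2. Freeness.}
Multiplication by $\pi$ on a $\Delta$-module belongs to $\fr$, so $G=\bigoplus_nG_n$ is a graded $k$-linear category.
Let $\overline f_Z$ be the part of path length one of $\widetilde f_Z$, reduced modulo $\pi$.
Let $K=\bigoplus_nK_n$ be the quotient of $\Q\otimes_Ok$ by the quadratic relations $\widetilde g_Z\overline f_Z$.
The argument for \eqref{mesh} gives exact sequences
$$
K_{n-2}(X,\tau Z)\to K_{n-1}(X,\theta Z)\to K_n(X,Z)\to0\qquad(n\ge1).
$$
The functor $\rho$ induces a graded functor $K\to G$ which maps these sequences to \eqref{right}.
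It is bijective in degree zero since $\Delta$ is split.
By induction on the degree, $K\cong G$.

Put $m_n(X,Z)=\sum_{i\le n}\dim_kG_i(X,Z)$.
The relations of $K$ hold in the associated graded category of $\B_n\otimes_Ok$ with respect to $\fa$.
That category is therefore a quotient of $K/K_{>n}$, and
\begin{equation}\label{upper}
\dim_k(\B_n(X,Z)\otimes_Ok)\le m_n(X,Z).
\end{equation}

We claim that $\B_n(X,Z)$ is $O$-free of rank $m_n(X,Z)$ and that the first map of \eqref{mesh} is split injective over $O$.
Assume that the first assertion holds for smaller values of $n$.
Tensoring \eqref{mesh} with $k$ and using \eqref{right}, we get
\begin{align*}
\dim_k(\B_n(X,Z)\otimes_Ok)&\ge\delta+m_{n-1}(X,\theta Z)-m_{n-2}(X,\tau Z)\\
&=m_n(X,Z).
\end{align*}
By \eqref{upper} this is an equality, so the first map of \eqref{mesh} is injective modulo $\pi$.
As it is a map of finitely generated free $O$-modules, it is split injective.
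The claim follows.

For large $n$ we have $m_n(X,Z)=\ell(\Hom_\Delta(X,Z))$, and hence the surjections $\B_{n+1}\to\B_n$ are isomorphisms.
Let $\B$ be their common value.
The ideal $\fa$ of $\B$ is nilpotent, $\rho$ induces a full and dense functor $\rho:\B\to\mod\Delta$, and each $\B(X,Y)$ is $O$-free with
\begin{equation}\label{rank}
\rank_O\B(X,Y)=\ell(\Hom_\Delta(\rho X,\rho Y)).
\end{equation}
Choose $P\in\B$ with $\rho P\cong\Delta$, and put $\Gamma=\B(P,P)$.
The vertices occurring in $P$ are exactly the projective ones.

{\em Step 3. Reduction modulo $\pi$.}
Put $\A=\B\otimes_Ok$ and $A=\Gamma/\pi\Gamma$.
We show that
$$
H=\A(P,-):\A\to\mod A
$$
is an equivalence.

We work in the category of contravariant $k$-linear functors from $\A$ to finite-dimensional vector spaces.
Since $\fa$ is nilpotent, its projective objects are the representable functors, and its simple objects are the functors $S_Z=\A(-,Z)/\fa(-,Z)$ for the vertices $Z$.
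Step 2 gives projective resolutions
\begin{equation}\label{res}
0\to\A(-,\tau Z)\to\A(-,\theta Z)\to\A(-,Z)\to S_Z\to0.
\end{equation}
So the global dimension is at most two, and the kernel of a morphism of representable functors is representable.

Equality in \eqref{upper} shows that the associated graded category of $\A$ is $G$.
Let $Z$ be a nonprojective vertex and $Y\in\A$.
The complex
$$
0\to\A(Z,Y)\to\A(\theta Z,Y)\to\A(\tau Z,Y)
$$
has a finite filtration whose graded pieces are exact by \eqref{left}, and so it is exact.
In view of \eqref{res}, this means that
\begin{equation}\label{ext}
\Ext^i(S_Z,\A(-,Y))=0\qquad(i=0,1).
\end{equation}
For $X\in\A$, the composition map $HX\otimes_A\A(-,P)\to\A(-,X)$ is bijective at $P$.
The composition factors of its kernel and cokernel are thus of the form $S_Z$ with $Z$ nonprojective.
By \eqref{ext}, applying $\Hom(-,\A(-,Y))$ to this map gives a bijection
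$$
\A(X,Y)\to\Hom(HX\otimes_A\A(-,P),\A(-,Y))=\Hom_A(HX,HY).
$$
Hence $H$ is fully faithful, and \eqref{rank} becomes
\begin{equation}\label{dim}
\dim_k\Hom_A(HX,HY)=\ell(\Hom_\Delta(\rho X,\rho Y)).
\end{equation}

The indecomposable projective $A$-modules are the $HP'$ with $P'$ a projective vertex, and their endomorphism rings have residue field $k$.
Let $S$ be a vertex that is a simple $\Delta$-module, with projective cover $P_S$ and injective hull $I$.
Applying \eqref{dim} to the pairs $(P',S)$, we see that $HS$ is simple and is the top of $HP_S$.
So every simple $A$-module arises in this way.
Applying \eqref{dim} to the pairs $(S',I)$ with $S'$ simple, we find that the socle of $HI$ is $HS$.
Thus $HI$ embeds in the injective hull $E$ of $HS$.
For each projective vertex $P'$ we have
\begin{align*}
\dim_k\Hom_A(HP',E)&=\dim_k\Hom_A(HP_S,HP')=\ell(\Hom_\Delta(P_S,P'))\\
&=\ell(\Hom_\Delta(P',I))=\dim_k\Hom_A(HP',HI).
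\end{align*}
Here the first and third equalities hold because both sides count the multiplicity of $HS$ in $HP'$ and of $S$ in $P'$, respectively.
Therefore $HI\cong E$.

Every $A$-module is the kernel of a homomorphism of injective modules, hence of $Hu$ for some morphism $u$ of $\A$.
The kernel of $\A(-,u)$ is representable, and evaluation at $P$ shows that $H$ is dense.

{\em Step 4. The element $t$.}
Since $\rho(\fa)=\fr$, for each $X\in\B$ we can choose $z_X\in\fa(X,X)$ such that $\rho(z_X)$ is multiplication by $\pi$.
Put $t_X=\pi1_X-z_X$.
Consider the endomorphisms $u\mapsto ut_X$ and $u\mapsto t_Yu$ of the free $O$-module $\B(X,Y)$, and let $r$ be its rank.
Each differs from multiplication by $\pi$ by a nilpotent endomorphism, and so has determinant $\pi^r$.
Each is therefore injective, with image of colength $r$.
Both images lie in the kernel of $\rho$, which has colength $r$ by \eqref{rank}.
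It follows that
\begin{equation}\label{kernel}
\B(X,Y)t_X=\{u\in\B(X,Y)\mid\rho(u)=0\}=t_Y\B(X,Y).
\end{equation}
Set $t=t_P$.
Then $t$ is nilpotent modulo $\pi\Gamma$, and \eqref{kernel} gives $t\Gamma=\Gamma t$ and $\Gamma/\Gamma t\cong\End_\Delta(\Delta)=\Delta$.

{\em Step 5. The lattices.}
Let $\LL$ consist of the lattices isomorphic to $L_X=\B(P,X)$ for some $X\in\B$.
There are natural isomorphisms $L_X/L_X\pi\cong HX$ and, by \eqref{kernel}, $L_X/L_Xt\cong\rho X$.
Assertion (1) is clear for $s=\pi$ and was shown in Step 4 for $s=t$.
The functors $\B\to\A\xrightarrow{H}\mod A$ and $\rho$ are full and dense, and each is the composite of the dense functor $X\mapsto L_X$ with one of the functors in (2).
Hence the functors in (2) are full and dense.

Finally, suppose that $u:L\to L'$ in $\LL$ becomes an isomorphism modulo $s$.
Its cokernel $C$ satisfies $C=Cs$.
As $s$ is nilpotent modulo $\pi\Gamma$, we get $C=C\pi$, and so $C=0$.
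The lattices $L$ and $L'$ have the same rank by (1), so $u$ is an isomorphism.
\end{proof}

We next glue these lattices to modules over an extension of $\Delta$.
The result contains Theorem \ref{twin}.

\begin{thm}\label{transfer}
Let $\Lambda$ be an $O$-algebra of finite length.
Let $J$ be an ideal such that $\pi J=0$ and $\Delta=\Lambda/J$ is split representation-finite.
Then there exist a finite-dimensional $k$-algebra $\Lambda'$ with $\Lambda'/\rad\Lambda'\cong\Lambda/\rad\Lambda$, an additive category $\N$, and representation equivalences
$$
\mod\Lambda\xleftarrow{\ F\ }\N\xrightarrow{\ F'\ }\mod\Lambda'
$$
such that $\ell(FN)=\ell(F'N)$ for all $N\in\N$.
In particular, there is a bijection between the isomorphism classes of modules over $\Lambda$ and over $\Lambda'$ which preserves $\ell$, direct sums and indecomposability.
\end{thm}

\begin{proof}
Take $\Gamma$, $t$ and $\LL$ as in Theorem \ref{lift}, and form the fiber product
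$$
B=\Lambda\times_\Delta\Gamma.
$$
We identify $J$ with the ideal $J\times0$ of $B$, so that $B/J=\Gamma$, and we write $t$ also for $(0,t)\in B$.
Then $tB=0\times t\Gamma=Bt$ and $B/Bt=\Lambda$.
Define
$$
\Lambda'=B/B\pi.
$$
If $t^m\in\pi\Gamma$, then $t^{m+1}\in\pi B$.
Since $B$ is a finitely generated $O$-module, both $B\pi$ and $Bt$ lie in $\rad B$.
Hence $\Lambda'/\rad\Lambda'\cong\Lambda/\rad\Lambda$.

Let $\N$ be the subcategory of $\mod B$ consisting of the modules $N$ with $N/NJ\in\LL$.
Let $s$ be either $t$ or $\pi$.
In both cases $sB=Bs$ and $Js=0$; for $s=\pi$ the latter is our hypothesis.
It suffices to prove that
$$
F_s:\N\to\mod(B/Bs),\qquad N\mapsto N/Ns
$$
is a representation equivalence and that $\ell(F_sN)$ does not depend on $s$.

Let $N\in\N$ and $L=N/NJ$.
If $x\in N$ satisfies $xs\in NJ$, then $x\in NJ$ because $s$ acts injectively on $L$, and so $xs=0$.
Thus $Ns\cap NJ=0$, and the natural map
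\begin{equation}\label{patch}
N\to(N/Ns)\times_{L/Ls}L
\end{equation}
is an isomorphism.
We also get an exact sequence $0\to NJ\to N/Ns\to L/Ls\to0$.
It gives $\ell(F_sN)=\ell(NJ)+\rank_OL$, which is independent of $s$.

Let $M$ be a module over $B/Bs$.
Then $M/MJ$ is a module over $\Gamma/\Gamma s$, so we may identify it with $L/Ls$ for some $L\in\LL$.
Consider the $B$-module
$$
N=M\times_{L/Ls}L\subseteq M\oplus L.
$$
Both projections are surjective, $J$ annihilates $L$, and $s$ annihilates $M$.
Therefore $NJ=MJ\oplus0$ and $Ns=0\oplus Ls$.
It follows that $N/NJ\cong L$ and $N/Ns\cong M$, so $F_s$ is dense.

Let $N,N'\in\N$, and put $L=N/NJ$ and $L'=N'/N'J$.
A homomorphism $\phi:N/Ns\to N'/N's$ induces a homomorphism $L/Ls\to L'/L's$, which lifts to some $\psi:L\to L'$ by Theorem \ref{lift}(2).
Through \eqref{patch}, the pair $(\phi,\psi)$ defines a homomorphism $N\to N'$ lifting $\phi$.
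So $F_s$ is full.

Suppose that $u:N\to N'$ is such that $F_su$ is an isomorphism.
Then the induced map $L\to L'$ is an isomorphism modulo $s$, hence an isomorphism by Theorem \ref{lift}(2).
Now \eqref{patch} shows that $u$ is an isomorphism.
\end{proof}

\begin{rem}
(1) For $\Delta=O/(\pi^2)$ one can take $\Gamma=O[x]/(x^2)$ and $t=\pi-x$, with $\LL$ consisting of the finite direct sums of copies of $\Gamma$ and $\Gamma/(x)$.
For $\Lambda=O/(\pi^3)$ and $J=(\pi^2)$ this gives $\Lambda'\cong k[x]/(x^3)$.
For $\Lambda=O[y]/(\pi,y)^2$ and $J=(y)$ it gives $\Lambda'\cong k[x,y]/(x,y)^2$.
The last algebra is representation-infinite, although $\Lambda/\pi\Lambda$ is representation-finite.\\
(2) Building an algebra over a field from a finite Auslander--Reiten quiver goes back to the standard forms of \cite{BG,BrG} and, for artin algebras, to Igusa and Todorov \cite{IT2}.
What Theorem \ref{lift} adds is a common lift of the two module categories, which allows the extension by $J$ to be moved from one side to the other.\\
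(3) The count in Step 2 is a Golod--Shafarevich argument, as in Anick's work on strongly free relations \cite{An}.
The gluing in Theorem \ref{transfer} is of the kind used by Milnor \cite[\S2]{M}.
\end{rem}

\section{Families of indecomposable modules}\label{families}

To apply Theorem \ref{transfer} we must first enlarge the residue field, so we begin with base change.
In this section $k$ is perfect.
For a perfect field $K$, let $O_K$ be the ring of Witt vectors of $K$ if $K$ has positive characteristic, and $K[[x]]$ otherwise.
We take $O=O_k$.
For an $O$-algebra $\Lambda$ of finite length and an algebraic extension $K$ of $k$, put $\Lambda_K=\Lambda\otimes_OO_K$.
The element $\pi$ is a uniformizer of $O_K$.
If $K/k$ is finite, then $O_K$ is finite \'etale over $O$.
In general $O_K/(\pi^n)$ is the union of the rings $O_{K'}/(\pi^n)$ for the finite subextensions $K'/k$, and it is free over each of them.

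The next two lemmas are standard descent arguments.

\begin{lem}\label{change}
Let $\Lambda$ be an $O$-algebra of finite length, and let $K/k$ be algebraic.
\begin{enumerate}[\rm(1)]
\item
If $K/k$ is finite, then each $\Lambda_K$-module $N$ is a direct summand of $N|_\Lambda\otimes_OO_K$.
In particular, restriction to $\Lambda$ is finite-to-one on isomorphism classes.
\item
If $\Lambda$ is representation-infinite, then so is $\Lambda_K$.
\item
If $\Lambda$ is representation-finite, then $\Lambda_{K'}$ is a split representation-finite $O_{K'}$-algebra for some finite extension $K'/k$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The multiplication map $O_K\otimes_OO_K\to O_K$ splits as a map of bimodules.
This gives the first assertion, and the Krull--Schmidt theorem gives the second.

(2) Suppose that $\Lambda_K$ is representation-finite.
Its indecomposable modules are finitely presented, so they are extended from modules $N_1,\dots,N_r$ over $\Lambda_{K'}$ for some finite subextension $K'/k$.
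Over $\Lambda$, every $\Lambda_K$-module is then a possibly infinite direct sum of copies of the $N_i$.
An indecomposable $\Lambda$-module $M$ is a direct summand of $M\otimes_OO_K$.
Being finitely generated, it is a summand of a finite direct sum of copies of the $N_i$, and hence of some $N_i|_\Lambda$.
So $\Lambda$ is representation-finite.

(3) Let $X$ be the direct sum of representatives of the indecomposable $\Lambda$-modules, and put $E=\End_\Lambda(X)$.
As $k$ is perfect, there is a finite extension $K'/k$ such that $(E/\rad E)\otimes_kK'$ is a product of matrix algebras over $K'$.
This ring is the quotient of $E\otimes_OO_{K'}$, the endomorphism ring of $X\otimes_OO_{K'}$, by a nilpotent ideal.
By (1), every indecomposable $\Lambda_{K'}$-module is a direct summand of $X\otimes_OO_{K'}$.
The assertion follows.
\end{proof}

\begin{lem}\label{field}
Suppose that $k$ is infinite, and let $A$ be a representation-infinite finite-dimensional $k$-algebra.
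Then $A$ has infinitely many isomorphism classes of modules of some fixed dimension.
\end{lem}

\begin{proof}
Let $\overline k$ be an algebraic closure of $k$.
By Lemma \ref{change}(2) and Theorem \ref{known}(1), for some $d$ the affine variety of $d$-dimensional $A_{\overline k}$-modules has infinitely many $\mathrm{GL}_d$-orbits.
Let $V$ be minimal among its closed invariant subsets with infinitely many orbits.
Then $V$ is irreducible, since $\mathrm{GL}_d$ is connected.
No orbit is dense in $V$, since such an orbit would be open and its complement would contradict minimality.

The variety $V$ is defined over a finite extension $K$ of $k$, and there is a finite surjective morphism $V\to\mathbb{A}^m$ over $K$.
The points lying over $\mathbb{A}^m(K)$ have bounded degree over $k$.
They are dense in $V$ because $K$ is infinite, so they meet infinitely many orbits.
We obtain extensions $K_i/k$ of bounded degree and $d$-dimensional $A_{K_i}$-modules $N_i$, for $i\ge1$, such that the modules $N_i\otimes_{K_i}\overline k$ are pairwise nonisomorphic.
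By Lemma \ref{change}(1), $N_i\otimes_{K_i}\overline k$ is a direct summand of $N_i|_A\otimes_k\overline k$.
Hence the modules $N_i|_A$, whose dimensions are bounded, fall into infinitely many isomorphism classes.
\end{proof}

We can now prove the main theorem for $O$-algebras.

\begin{thm}\label{bt}
Let $\Lambda$ be a representation-infinite $O$-algebra of finite length.
\begin{enumerate}[\rm(1)]
\item
If $k$ is infinite, then for infinitely many $n$ there are infinitely many isomorphism classes of indecomposable $\Lambda$-modules of length $n$.
\item
The algebra $\Lambda$ has a generic module.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Passing to a quotient, we may assume that all proper quotients of $\Lambda$ are representation-finite.
Let $J$ be a minimal nonzero ideal.
Then $\pi J=0$, and $\Delta=\Lambda/J$ is representation-finite.
By Lemma \ref{change} there is a finite extension $K/k$ such that $\Delta_K$ is split representation-finite, while $\Lambda_K$ is representation-infinite.

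Apply Theorem \ref{transfer} over $O_K$ to $\Lambda_K$ and its ideal $J\otimes_OO_K$.
The resulting $K$-algebra $\Lambda'$ is representation-infinite.
By Lemma \ref{field}, it has infinitely many isomorphism classes of modules of some dimension $d$.
Hence $\Lambda_K$ has infinitely many isomorphism classes of modules of length $d$ over $O_K$.
By Lemma \ref{change}(1), their restrictions give infinitely many isomorphism classes of $\Lambda$-modules $M$ with $\ell(M)=d\,[K:k]$.
Among their indecomposable summands, infinitely many pairwise nonisomorphic ones have the same length.
Theorem \ref{known}(3) finishes the proof.

(2) The algebra $\Lambda_{\overline k}$ is representation-infinite by Lemma \ref{change}(2).
Applying (1) over $O_{\overline k}$, we get infinitely many pairwise nonisomorphic indecomposable $\Lambda_{\overline k}$-modules $U_i$ whose lengths over $O_{\overline k}$ are bounded by some $d$.
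Each $U_i$ is extended from a $\Lambda_{K_i}$-module $N_i$ with $K_i/k$ finite.
The ring $O_{K_i}$ acts on $N_i$ by $\Lambda$-endomorphisms, and $N_i$ has length at most $d$ over it.
So $N_i|_\Lambda$ and all its direct summands have endolength at most $d$.

By Lemma \ref{change}(1), $U_i$ is a direct summand of $M_i\otimes_OO_{\overline k}$ for some indecomposable summand $M_i$ of $N_i|_\Lambda$.
A fixed $\Lambda$-module accounts for only finitely many of the $U_i$ in this way.
Thus the $M_i$ fall into infinitely many isomorphism classes, and Theorem \ref{known}(4) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The center of $\Lambda$ is a finite product of artinian local rings, and one of the corresponding factors of $\Lambda$ is representation-infinite.
So we may assume that the center $C$ is local, with perfect residue field $k$.
By Cohen's structure theorem there is a local homomorphism $O_k\to C$ inducing the identity on $k$.
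It makes $\Lambda$ an $O_k$-algebra of finite length, and Theorem \ref{bt} gives (1) and (2).
The last assertion holds because finite fields are perfect.
\end{proof}

\begin{proof}[Proof of Corollary \ref{gaps}]
As above, we may assume that $\Lambda$ is an $O$-algebra of finite length, now with $k$ algebraically closed.
Lengths are Morita invariant, so we may also assume that $\Lambda/\rad\Lambda$ is a product of copies of $k$.
Then length coincides with $\ell$ over $\Lambda$, over its quotients, and over the algebras attached to them by Theorem \ref{transfer}.

If $\Lambda$ is representation-finite, apply Theorem \ref{transfer} with $J=0$ and use Theorem \ref{known}(2).
Otherwise, choose a representation-infinite quotient of $\Lambda$ all of whose proper quotients are representation-finite, and apply Theorem \ref{transfer} to it with $J$ a minimal nonzero ideal.
The resulting $k$-algebra is representation-infinite, so it has indecomposable modules of every positive length by Theorem \ref{known}(1) and (2).
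Hence so does $\Lambda$.
\end{proof}

\end{document}
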